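# Stability of wave trains under bounded wavenumber modulations, and Whitham's equation beyond shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a diffusively spectrally stable wave train of a quasilinear or fully nonlinear parabolic system on $\mathbb R^n$. We prove that it is nonlinearly stable against all perturbations that are uniformly small in amplitude and local wave vector. No localization is required, and the phase perturbation may grow linearly. For all time, the phase stays within $O(\sqrt{1+t})$ of the viscosity solution of $\Phi_t+\omega(\nabla\Phi)=0$. This justifies Whitham's modulation equation after shocks have formed. We also prove diffusive decay for bounded phase perturbations of any size, and convergence to rarefaction waves. The main tool is a substitute for the maximum principle: the top of the spectrum of a Schrödinger operator built from the solution decreases in time.

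## 1. Introduction

### 1.1 Setting

Consider
$$u_t=F(u,\nabla u,\nabla^2u),\qquad x\in\mathbb R^n,\quad u\in\mathbb R^N,\tag{1.1}$$
with a wave train solution $u_*=p(k_0\cdot x-\omega_0t)$. Here $k_0\ne0$, the profile $p$ is smooth, nonconstant and $2\pi$-periodic, and $F$ is smooth near the values of $(u_*,\nabla u_*,\nabla^2u_*)$.

This includes the systems $u_t=(a(u)u_x)_x+f(u,u_x)$ studied by Meyries, Rademacher and Siero [16], such as the Gray–Scott–Klausmeier model. They show that unstable spectrum implies nonlinear instability of wave trains, and leave nonlinear stability aside.

By a linear change of $x$ and passage to a moving frame, we may take $k_0=e_1$ and $\omega_0=0$. We do so in the hypotheses and proofs. Let $L$ be the linearization at $p(x_1)$, with principal part $A_{ij}(x_1)\partial_i\partial_j$. For $\xi\in[-\frac12,\frac12]\times\mathbb R^{n-1}$, let $L(\xi)=e^{-i\xi\cdot x}Le^{i\xi\cdot x}$ act on $2\pi$-periodic functions of $x_1$. We assume parabolicity and the usual diffusive spectral stability:

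* **(P)** For $\xi\in\mathbb R^n\setminus\{0\}$, the eigenvalues of $A_{ij}(x_1)\xi_i\xi_j$ have positive real part.
* **(D)** The spectra of all $L(\xi)$ lie in $\{\operatorname{Re}\lambda<0\}$, except for an algebraically simple eigenvalue $0$ of $L(0)$. Its continuation satisfies $\operatorname{Re}\lambda(\xi)\le-c|\xi|^2$ for small $\xi$, with $c>0$.

The wave then belongs to a smooth family $p_k(k\cdot x-\omega(k)t)$, for $k$ near $k_0$ (see §2). Modulation theory predicts that the phase of a modulated wave obeys Whitham's equation
$$\Phi_t+\omega(\nabla\Phi)=0.\tag{1.2}$$

### 1.2 Previous results

Stability under localized perturbations was proved by Schneider [20], Uecker [21], Johnson and Zumbrun [14], and others. For semilinear systems on the line, phase offsets were treated in [13, 19, 12].

The strongest results for nonlocalized data that I know of are also semilinear and one-dimensional. De Rijk [5] treats small bounded perturbations. Alexopoulos and de Rijk [1] treat phase perturbations bounded by any $M$, with a smallness threshold for the wavenumber perturbation that depends on $M$. Three problems have remained.

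1. **Wavenumber offsets.** Stability under such offsets is stated as open in [1, Remark 1.1]. Mixing of different wavenumbers is known for the real Ginzburg–Landau equation, where $\omega\equiv0$ [3, 11]. Doelman, Sandstede, Scheel and Schneider [8] constructed individual weak shocks and proved their stability under localized perturbations.
2. **Higher dimensions.** Stability of planar wave trains under bounded perturbations is conjectured in [5, §6.5]. De Rijk and van Winden [6] proved the analogue for planar fronts, as a step towards this conjecture.
3. **Validity of (1.2).** The justification in [8] covers smooth solutions on finite time intervals, before shocks form.

We solve all three for the general system (1.1), for wave vectors in a fixed neighbourhood of $k_0$.

### 1.3 Results

Fix $\alpha\in(0,1)$. Call a pair $(u,\phi)$ of functions on $\mathbb R^n$ **$\varepsilon$-admissible** if
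$$\|\nabla\phi-k_0\|_{C^{1+\alpha}(\mathbb R^n)}+\|u-p(\phi)\|_{C^{2+\alpha}(\mathbb R^n)}\le\varepsilon .$$
No bound on $\phi-k_0\cdot x$ is imposed. Under (P) and (D) there are $\varepsilon_0,C>0$ such that the following theorems hold for all $\varepsilon\le\varepsilon_0$ and all $\varepsilon$-admissible $(u_0,\phi_0)$.

**Theorem 1 (stability).**

(a) The solution of (1.1) with $u(0)=u_0$ is global. There is a phase $\phi$ with $\phi(0)=\phi_0$ such that $(u(t),\phi(t))$ is $C\varepsilon$-admissible for all $t\ge0$.

(b) Any two such solutions satisfy, for all $t\ge0$,
$$\|u(t)-\tilde u(t)\|_\infty+\|\phi(t)-\tilde\phi(t)\|_\infty\le C\big(\|u_0-\tilde u_0\|_\infty+\|\phi_0-\tilde\phi_0\|_\infty\big).$$

Thus every solution in this class is Lyapunov stable, whatever pattern of interacting shocks and rarefactions it contains.

**Theorem 2 (Whitham's equation for all time).** Let $\Phi$ be the viscosity solution of (1.2) with $\Phi(0)=\phi_0$. Then
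$$\|\phi(t)-\Phi(t)\|_\infty\le C\varepsilon\sqrt{1+t}\qquad(t\ge0).$$

No convexity of $\omega$ is assumed. Since $|\nabla\Phi-k_0|\le\varepsilon$ for all time, only the values of $\omega$ near $k_0$ matter.

To see the hyperbolic limit, take $\varepsilon_0$-admissible data with $h\phi_0^h(\cdot/h)\to\Phi_0$ uniformly as $h\to0$. Let $\Phi$ be the viscosity solution with data $\Phi_0$. Scaling and the contraction property of (1.2) give
$$|h\phi^h(X/h,T/h)-\Phi(X,T)|\le\|h\phi^h_0(\cdot/h)-\Phi_0\|_\infty+C\sqrt{h^2+hT}.$$
In particular, for $n=1$ the rescaled wavenumber converges weak-$*$ to the entropy solution of $k_T+\omega(k)_X=0$, for all $T$. The size of the wavenumber variation stays fixed in this limit.

For the last theorem, put
$$\operatorname{dist}_k(u;x_0)=\inf_{\vartheta\in\mathbb R}\|u(x)-p_k(k\cdot x+\vartheta)\|_{C^2(B_1(x_0))}.$$

**Theorem 3 (asymptotics).**

(a) Suppose $M:=\varepsilon+\|\phi_0-k\cdot x\|_\infty<\infty$ for some $k$. Then
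$$\|\phi(t)-k\cdot x+\omega(k)t\|_\infty\le CM,\qquad \sup_x\operatorname{dist}_k(u(t);x)\le \frac{C(M+M^2)}{\sqrt{1+t}}.$$
If $k=k_0$, then $(u(t),\phi(t))$ is $C(M+M^2)(1+t)^{-1/2}$-admissible.

(b) Let $\Phi$ be a Lipschitz solution of (1.2) with $|\nabla\Phi-k_0|\le\varepsilon$ and $\sup_{t>0}t\|\nabla^2\Phi(t)\|_\infty<\infty$. Suppose $\phi_0-\Phi(0)$ is bounded. Then, as $t\to\infty$,
$$\|\phi(t)-\Phi(t)\|_\infty=O(\log t),\qquad\sup_x\operatorname{dist}_{\nabla\Phi(x,t)}(u(t);x)=O(t^{-1/4}\log^2t).$$

In (a), the threshold $\varepsilon_0$ does not depend on $M$. For semilinear reaction–diffusion systems, a perturbation that is small in $L^\infty$ is small in $C^{2+\alpha}$ at time $1$. So Theorems 1 and 3(a) give the multidimensional stability conjectured in [5].

Part (b) applies to centred rarefaction waves. In that case $n=1$, $\omega''(k_0)\neq0$, the function $\phi_0-k_\pm x$ is bounded on $\mathbb R_\pm$, and $\omega'(k_-)<\omega'(k_+)$. We do not claim that the rate in (b) is optimal.

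### 1.4 Method

The local wavenumber obeys a viscous conservation law with higher-order and nonlocal corrections. A model is $q_t+qq_x=q_{xx}+q_{xxx}$. The corrections destroy the maximum principle, and they do not decay, because shocks persist.

We replace the supremum of a function $V$ by its *soft maximum*
$$\Lambda_\kappa(V)=\sup\Big\{\int V\chi^2-\kappa\int|\nabla\chi|^2:\ \chi\in C_c^\infty,\ \int\chi^2=1\Big\}.$$
Diffusion decreases $\Lambda_\kappa$ at a rate comparable to $\kappa\int|\nabla^2\chi|^2$, where $\chi$ is the ground state. This gain absorbs the corrections.

Several ingredients come from earlier work. The modulated coordinates are those of [8, 14], and mode filters go back to [20]. Weighted energy estimates for Hamilton–Jacobi equations were suggested by Evans's adjoint method [9]. A ground state energy serves as a monotone quantity in Perelman's work on Ricci flow [17]. Inequality (5.1) is known from the quantum drift–diffusion equation [15].

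**Conventions.** Repeated indices are summed, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We write $\|\cdot\|$ for the $L^2(\mathbb R^n)$ norm, $\|\cdot\|_{\alpha,\mathcal I}$ for the $C^{\alpha,\alpha/2}(\mathbb R^n\times\mathcal I)$ norm, and $\operatorname{av}$ for the mean over a period.

Parameters $\delta,\mu,R,T_0,\beta_0,\varepsilon_0$ are fixed in this order. Constants written $C_0$ are independent of all of them. In §§3–8, constants $C,c$ never depend on the solution or on the quantities $T,\beta,\beta_0,\kappa,\sigma$ introduced below.

## 2. A parabolic system for phase and remainder

We seek $u$ in the form
$$u(y-\gamma(y,t)e_1,t)=U(y,t):=p(y_1)+v(y,t).\tag{2.1}$$
In these coordinates $\nabla_x$ becomes $\nabla^\gamma=\nabla+(1-\partial_1\gamma)^{-1}\nabla\gamma\,\partial_1$. We are free to prescribe the evolution of $\gamma$, and we take
$$\begin{aligned}\gamma_t&=\Delta\gamma+p'\cdot v,\\ v_t&=F(U,\nabla^\gamma U,\nabla^\gamma\nabla^\gamma U)-(\Delta\gamma+p'\cdot v)\nabla_1^\gamma U .\end{aligned}$$
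Any solution with $|\nabla\gamma|\le\frac12$ gives a solution of (1.1).

Put $W=(\gamma,v)$, $\mathbf e=(1,0)$ and $\mathsf DW=(v,\nabla W,\nabla^2W)$. The system reads
$$W_t=\mathcal F(y_1,\mathsf DW),\qquad\mathcal F(y_1,0)=0,\tag{2.2}$$
with $\mathcal F$ smooth and periodic in $y_1$. It is invariant under $W\mapsto W+c\mathbf e$.

Let $\mathcal L_0$ be the linearization at $0$. In the variables $\gamma$ and $z=v+p'\gamma$ it is triangular:
$$z_t=Lz,\qquad\gamma_t=(\Delta-|p'|^2)\gamma+p'\cdot z .$$
The operators $(\nabla+i\xi)^2-|p'|^2$ are negative definite. Hence $\mathcal L_0$ satisfies (P) and (D), with neutral mode $\mathbf e$. Until §9 we work only with (2.2), and use both $x$ and $y$ for its space variable.

**Exact waves.** Let $w^*$ be the periodic left null function of $\mathcal L_0$ with $\operatorname{av}(w^*\cdot\mathbf e)=1$. On periodic $w$ with $\operatorname{av}(w^*\cdot w)=0$, the map $(w,H)\mapsto\mathcal L_0w+H\mathbf e$ is invertible. The implicit function theorem therefore gives, for small $r\in\mathbb R^n$, a smooth family of solutions
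$$W_r=\ell_r\mathbf e+w_r(y_1),\qquad\ell_r=r\cdot y-H(r)t.$$
Here $w_r$ is periodic, $\operatorname{av}(w^*\cdot w_r)=0$, and $W_0=0$.

Let $\gamma_r$ be the first component of $w_r$. Under (2.1) we have $k\cdot x-\omega(k)t=y_1-\gamma_r(y_1)/(1-r_1)$, where
$$k=e_1+\frac r{1-r_1},\qquad\omega(k)=\frac{H(r)}{1-r_1}.\tag{2.3}$$
So $W_r$ is a wave train of (1.1) with wave vector $k$. This is the family $p_k$.

**Local theory.** We use the Schauder theory and fundamental solution bounds for Petrovskii parabolic systems [10], in the following forms.

**(L1)** For every $T$ there is $C_T$ with the following property. If $\|\mathsf DW(0)\|_{C^\alpha}\le1/C_T$, then (2.2) has a unique solution on $[0,T]$ with $W-W(0)\in C^{2+\alpha,1+\alpha/2}$. This difference has norm at most $C_T\|\mathsf DW(0)\|_{C^\alpha}$ and is $C^1$ in the data. (Apply the implicit function theorem to $W-W(0)$.)

The other two facts concern solutions of
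$$Y_t=\mathcal L_0Y+B\,\mathsf DY,\qquad\|B\|_{\alpha,[0,T]}\text{ small},\quad\|\mathsf DY\|_{\alpha,[0,T]}<\infty.\tag{2.4}$$
Differences of solutions of (2.2) with small $\mathsf DW$ are of this type. So are solutions of the linearization about such a solution.

**(L2)** $\|Y(t)\|_\infty\le Ce^{Ct}\|Y(0)\|_\infty$. The same holds for $e^{-\langle y-y_0\rangle}Y$, which solves a system with the same principal part.

**(L3)** For $t\ge2$ and $Q_j=B_j(x)\times[t-j,t]$,
$$\|\mathsf DY\|_{C^{\alpha,\alpha/2}(Q_1)}\le C\inf_c\|Y-c\mathbf e\|_{L^2(Q_2)}\le C\|\mathsf DY\|_{L^2(Q_2)} .$$
The first inequality is the interior estimate. The second is Poincaré's inequality, since $|Y_t|\le C|\mathsf DY|$.

## 3. Mode filters

Let $\mathcal L_r$ be the linearization of (2.2) at $W_r$. It has periodic, time-independent coefficients, and $\mathcal L_r\mathbf e=0$. For small $r$ and $\xi$, let $\lambda_r(\xi)$ be the simple eigenvalue of $\mathcal L_r(\xi)$ near $0$. Let $w^*_{r,\xi}$ be its left eigenfunction for the bilinear pairing, normalized by $\operatorname{av}(w^*_{r,\xi}\cdot\mathbf e)=1$.

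Fix an even $\eta_1\in C_c^\infty(B_1)$ with $0\le\eta_1\le1$ and $\eta_1=1$ on $B_{1/2}$. For small $\delta<\frac14$, put $\eta(\xi)=\eta_1(\xi/\delta)$ and
$$\Pi_r^\circ Y(x)=\int\Big[(2\pi)^{-n}\int e^{i\xi\cdot(x-y)}\eta(\xi)w^*_{r,\xi}(y_1)\,d\xi\Big]\cdot Y(y)\,dy .$$
The kernel is real, smooth, and Schwartz in $x-y$. The output is *band-limited*, meaning that its Fourier transform is supported in $\operatorname{supp}\eta$.

Expanding $w^*_{r,\xi}$ in a Fourier series shows that $\Pi_r^\circ(G\mathbf e)=\eta(-i\nabla)G$ for band-limited $G$. It also shows that $\Pi_r^\circ w=\operatorname{av}(w^*_{r,0}\cdot w)$ for periodic $w(y_1)$. Define
$$\Pi_r=(1-s(r)\cdot\nabla)\Pi_r^\circ,\qquad s_j(r)=\operatorname{av}(w^*_{r,0}\cdot\partial_{r_j}w_r).$$
Then $\Pi_0=\Pi_0^\circ$, and
$$\begin{gathered}\Pi_r\mathcal L_r=\lambda_r(-i\nabla)\Pi_r,\qquad\Pi_r\mathbf e=1,\\ \Pi_rW_{r'}=\ell_{r'}+c(r,r'),\qquad\Pi_r\partial_rW_r=\partial_r\ell_r,\end{gathered}\tag{3.1}$$
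where $c(r,r')$ is smooth and $c(0,\cdot)=0$. The factor $1-s\cdot\nabla$ was inserted to obtain the last identity.

We use two elementary facts repeatedly.

* If an operator has a rapidly decaying kernel and annihilates $\mathbf e$, its value on $Y$ at $x$ is at most $C_j\sup_y\langle x-y\rangle^{-j}|\mathsf DY(y)|$, for every $j$. This applies to $\nabla^i\partial_r^l\Pi_r$ when $i+l\ge1$.
* If $G$ is band-limited, a smooth Fourier multiplier vanishing at $0$ acts on $G$ as a Schwartz convolution of $\nabla G$.

Since $\partial_rW_r$ solves the linearized equation, (3.1) gives $\nabla_\xi\lambda_r(0)=-iH'(r)$. Taylor expansion then shows that, on band-limited functions,
$$\lambda_r(-i\nabla)=-H'(r)\cdot\nabla+a(r):\nabla^2+m_r^{ijl}*\partial_{ijl}.\tag{3.2}$$
The matrix $a(r)$ is real and symmetric. By (D), $a(r)\ge a_0\,\mathrm{Id}$ for small $r$, with $a_0>0$.

We take the Fourier transform of $m_r^{ijl}$ to be the corresponding Taylor remainder coefficient multiplied by $\eta(\xi/2)$. By scaling, $|\nabla m_r(h)|\le C_j\delta^{n+1}\langle\delta h\rangle^{-j}$ with $C_j$ independent of $\delta$. Thus $\bar m(h)=\sup_r|\nabla m_r(h)|$ decays rapidly, and
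$$\int\bar m\le C_0\delta .\tag{3.3}$$
We fix $\delta$ so small that the finitely many expressions $C_0\delta$ occurring below are at most $a_0/8$.

Put $d=n+5$ and $K(x)=c_R\langle x/R\rangle^{-d}$, normalized by $\int K=1$. Uniformly in $R\ge1$,
$$\begin{gathered}|\nabla^jK|\le C_jR^{-j}K,\qquad K*K\le C_0K,\\ \frac{K(x+h)}{K(x)}\le C_0\langle h\rangle^d,\qquad\Big|\frac{K(x+h)}{K(x)}-1\Big|\le\frac{C_0}R\langle h\rangle^{d+1}.\end{gathered}\tag{3.4}$$
For $z_0=(x_0,t_0)$, define
$$\|f\|_{z_0}^2=\int_0^{t_0}\!\!\int e^{-\mu(t_0-t)}K(y-x_0)^2|f(y,t)|^2\,dy\,dt .$$
Operators with rapidly decaying kernels are bounded in this norm.

**Lemma 4.** There is $\mu>0$ such that, for every large $R$, solutions of (2.4) satisfy
$$\|\mathsf DY\|_{z_0}\le C\|\nabla\Pi_0Y\|_{z_0}+Ce^{-\mu t_0/2}\|\mathsf DY\|_\infty .$$

*Proof.* Let $P(\xi)$ be the spectral projection of $\mathcal L_0(\xi)$ for $\lambda_0(\xi)$. Let $\mathcal P$ be the operator on $L^2(\mathbb R^n)$ with Bloch symbol $\eta(\xi)P(\xi)$. By Plancherel, $\|\mathcal PX\|\le C\|\Pi_0X\|$.

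The operator $\mathcal L_0-\mathcal P$, with domain $H^2$, generates an analytic semigroup [2]. By (D), each of its Bloch operators has spectrum in the open left half-plane. For fixed $\lambda$ with $\operatorname{Re}\lambda\ge0$, their resolvents are bounded uniformly in $\xi$: use continuity for bounded $\xi$ and ellipticity for large $\xi$. So the semigroup decays exponentially.

De Simon's maximal regularity theorem [7] now gives, whenever $X(0)=0$,
$$\|X\|_{L^2H^2}\le C\|(\partial_t-\mathcal L_0)X\|_{L^2L^2}+C\|\Pi_0X\|_{L^2L^2},\tag{3.5}$$
with $C$ independent of the length of the time interval.

Put $G=\Pi_0Y$, $Y^\circ=Y-G\mathbf e$ and $f=B\,\mathsf DY$. Then $\|Y^\circ\|_\infty\le C\|\mathsf DY\|_\infty$, and
$$\begin{aligned}(\partial_t-\mathcal L_0)Y^\circ&=f-(\Pi_0f)\mathbf e-(\lambda_0(-i\nabla)G)\mathbf e+\mathcal L_0(G\mathbf e),\\ \Pi_0Y^\circ&=(1-\eta(-i\nabla))G .\end{aligned}$$
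Both right sides have $\|\cdot\|_{z_0}$ norm at most $C\|f\|_{z_0}+C\|\nabla G\|_{z_0}$.

Apply (3.5) to $X=\min(t,1)\,e^{-\mu(t_0-t)/2}K(y-x_0)Y^\circ$. By (3.4), the commutators with the exponential and with $K$ contribute $O(\mu+R^{-1})\|X\|_{L^2H^2}$, which is absorbed. The time cutoff contributes $Ce^{-\mu t_0/2}\|\mathsf DY\|_\infty$. Finally, use $\mathsf DY=\mathsf DY^\circ+\mathsf D(G\mathbf e)$ and absorb $\|f\|_{z_0}\le\|B\|_\infty\|\mathsf DY\|_{z_0}$. ∎

## 4. The phase equation

**Standing assumptions for §§4–6.** $W$ solves (2.2) on $[0,T]$, and $Z$ solves the linearization about $W$. The choice $Z=0$ is allowed. We have $|r_0|\le\beta_0$ and $\mathcal N[0,T]\le\beta$, where $0<\beta\le\beta_0$ and
$$\mathcal N(\mathcal I)=\|\mathsf D(W-W_{r_0})\|_{\alpha,\mathcal I}+\|\mathsf DZ\|_{\alpha,\mathcal I}+\|Z\|_{L^\infty(\mathbb R^n\times\mathcal I)} .$$

Define the local slope $q=\nabla\Pi_0W$. Filtering at this slope gives
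$$\psi(x,t)=\big[\Pi_rW(x,t)-c(r,r)\big]_{r=q(x,t)},\qquad\zeta(x,t)=\big[\Pi_rZ(x,t)\big]_{r=q(x,t)}.$$
Put
$$g_0=(q-r_0,\Pi_0Z),\qquad g=(\nabla\psi-r_0,\zeta).$$
Then $|\psi-\gamma|\le C\|\mathsf DW\|_\infty$, and $g_0$ and its spatial derivatives are $O(\beta)$.

Apply Lemma 4 and (L3) to $W-W_{r_0}$ and $Z$, starting from a time $t_1$. Since $|Z|\le|\Pi_0Z|+C\|\mathsf DZ(t)\|_\infty$, we obtain, for $t_1+2\le t_2\le T$,
$$\mathcal N[t_2,T]\le C_2\Big(\sup_{t_1\le t\le T}\|g_0(t)\|_\infty+e^{-\mu(t_2-t_1)/2}\beta\Big).\tag{4.1}$$
So it suffices to control $g_0$.

Errors will be measured by the function $\mathcal E=\rho^2$, $\rho>0$, defined by
$$\mathcal E_t=-\mu\mathcal E+K*|\nabla g_0|^2,\qquad\mathcal E(0)=\beta^2 .$$
We have $\rho\le C\beta$. By (3.4), also $|\nabla^j\mathcal E|\le C_jR^{-j}\mathcal E$ and $\mathcal E(x+h,t)\le C_0\langle h\rangle^d\mathcal E(x,t)$.

**Lemma 5.** Let $t_0\ge2$, $\bar q=q(z_0)$, $\rho_0=\rho(z_0)$ and $Y=W-W_{\bar q}$. Then, for all $x$,
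$$|\mathsf DY(x,t_0)|+|\mathsf DZ(x,t_0)|\le C\langle x-x_0\rangle^d\rho_0 .$$

*Proof.* By (L3) and (3.4), it suffices to show $\|\mathsf DY\|_{z_0}+\|\mathsf DZ\|_{z_0}\le C\rho_0$. For $Z$ this is Lemma 4.

For $Y$, we have $\nabla\Pi_0Y=q-\bar q$ and $\mathsf DY=O(\beta)$. So Lemma 4 gives
$$\|\mathsf DY\|_{z_0}\le C\|q-\bar q\|_{z_0}+C\rho_0 .$$
Since $q$ is band-limited,
$$|\nabla q(y,t)|^2\le C(K*|\nabla q|^2)(y,t)\le C\langle y-x_0\rangle^d(K*|\nabla q|^2)(x_0,t).$$
As $\int K^2\langle y\rangle^{d+2}<\infty$, it follows that $\|q(y,t)-q(x_0,t)\|_{z_0}\le C\rho_0$.

An integration by parts in $t$ gives the Hardy inequality
$$\int_0^{t_0}e^{-\mu(t_0-t)}|q(x_0,t)-\bar q|^2dt\le\frac4{\mu^2}\int_0^{t_0}e^{-\mu(t_0-t)}|q_t(x_0,t)|^2dt .$$
Moreover $q_t=\lambda_0(-i\nabla)q+\nabla\Pi_0(B\,\mathsf DY)$ with $B=O(\beta_0)$. So the right side is at most $C\rho_0^2+C\beta_0^2\|\mathsf DY\|_{z_0}^2$. The last term is absorbed. ∎

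Define the scalar operators
$$\mathcal A=a(q):\nabla^2-H'(q)\cdot\nabla,\qquad\mathcal Rf(x)=\int m^{ijl}_{q(x,t)}(h)\,\partial_{ijl}f(x-h)\,dh .$$

**Proposition 6.** For $t\ge2$, the following hold pointwise:
$$|\nabla^jq|+|\nabla^jg|\le C_j\rho\quad(j\ge1),\qquad|g-g_0|+|\nabla(g-g_0)|\le C\beta_0\rho,\tag{4.2}$$
$$\psi_t+H(\nabla\psi)=a(q):\nabla^2\psi+\mathcal R\psi+O(\mathcal E),\tag{4.3}$$
$$g_t=\mathcal Ag+\mathcal Rg+O(\mathcal E),\tag{4.4}$$
$$\mathcal E_t+|\mathcal A\mathcal E|+|\mathcal R\mathcal E|\le-\tfrac\mu2\mathcal E+2K*|\nabla g|^2.\tag{4.5}$$

*Proof.* Fix $z_0$ and keep the notation of Lemma 5. Write $f=O_*(\tau)$ if $f(\cdot,t_0)$ and each of its spatial derivatives is bounded by $C\tau\langle x-x_0\rangle^C$, with $C$ depending on the order. This notation is compatible with products, differentiation and Schwartz convolution.

Put $G=\Pi_{\bar q}Y$. By Lemma 5 and $|Y_t|\le C|\mathsf DY|$, $|Z_t|\le C|\mathsf DZ|$, the functions
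$$q-\bar q,\qquad\nabla G,\qquad\nabla\Pi_{\bar q}Z,\qquad(\partial_r^l\Pi_r)Y,\qquad(\partial_r^l\Pi_r)Z\qquad(l\ge1)$$
and their time derivatives are $O_*(\rho_0)$, uniformly in $r$.

By Taylor's formula, $(\partial_t-\mathcal L_{\bar q})Y=O(|\mathsf DY|^2)$ and $(\partial_t-\mathcal L_{\bar q})Z=O(|\mathsf DY||\mathsf DZ|)$. Hence
$$(\partial_t-\lambda_{\bar q}(-i\nabla))G=O_*(\rho_0^2),\qquad(\partial_t-\lambda_{\bar q}(-i\nabla))\Pi_{\bar q}Z=O_*(\rho_0^2).\tag{4.6}$$

Next, $\Pi_rW-c(r,r)=\ell_r+\Pi_r(W-W_r)$. By the last identity in (3.1), its $r$-derivative is
$$(\partial_r\Pi_r)(W-W_r)=(\partial_r\Pi_r)Y+c'(r,\bar q)-c'(r,r),$$
where $c'$ denotes the derivative in the first argument. Integrate along the segment from $\bar q$ to $q(x,t)$, and do the same for $\Pi_rZ$. This gives
$$\psi=\ell_{\bar q}+G+O_*(\rho_0^2),\qquad\zeta=\Pi_{\bar q}Z+O_*(\rho_0^2).\tag{4.7}$$
The time derivatives of both remainders are also $O_*(\rho_0^2)$.

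Now evaluate at $z_0$. Since $\Pi_{\bar q}-\Pi_0$ maps $Y$ and $Z$ to $O_*(\beta_0\rho_0)$, (4.7) gives (4.2). Equations (3.2), (4.6) and (4.7) give (4.4). They also give (4.3), because at $z_0$
$$H(\nabla\psi)=H(\bar q)+H'(\bar q)\cdot\nabla G+O(\rho_0^2).$$

Finally, $|\mathcal A\mathcal E|+|\mathcal R\mathcal E|\le CR^{-1}\mathcal E$ with $C$ independent of $R$. Fix $R$ so large that this is at most $\mu\mathcal E/4$. By (4.2) and (3.4),
$$K*|\nabla g_0|^2\le2K*|\nabla g|^2+C\beta_0^2\mathcal E.$$
This proves (4.5) for small $\beta_0$. ∎

## 5. The soft maximum

Let $V$ be smooth, with all derivatives of positive order bounded, and suppose $V+\sigma\langle x\rangle$ is bounded above for some $\sigma>0$. Then $\Lambda=\Lambda_\kappa(V)$ is the top eigenvalue of $\kappa\Delta+V$. Its normalized eigenfunction $\chi$ is positive and decays exponentially with all its derivatives.

Positivity and Taylor's formula give $|\nabla\chi|^2/\chi\le C_0(\chi+\sup_{B_1(x)}|\nabla^2\chi|)$. So this quotient also decays exponentially, which justifies the integrations by parts below. Put
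$$\Sigma=\chi\nabla^2\log\chi,\qquad J=\|\Sigma\| .$$

**Lemma 7.** We have
$$\|\nabla^2\chi\|+\big\||\nabla\chi|^2/\chi\big\|+\|\nabla\chi\|^2\le C_0J.\tag{5.1}$$
For bounded $f$ and $h\in\mathbb R^n$,
$$\|\chi f(\cdot-h)\|\le2\|\chi f\|+C_0|h|^2J\|f\|_\infty,\qquad\|f\nabla\chi\|^2\le C_0J\|f\|_\infty\|\chi f\|,\tag{5.2}$$
$$\|\chi\,(V(\cdot-h)-V)\|\le C_0J\big(\kappa+|h|^3\|\nabla V\|_\infty\big).\tag{5.3}$$
For a vector field $b\in C^1_b$ and a symmetric matrix field $A\in C_b^2$,
$$\Big|\int\chi^2\,b\cdot\nabla V\Big|\le\kappa J\|\chi\nabla b\|,\tag{5.4}$$
$$\Big|\int\chi^2A:\nabla^2V+2\kappa\int A_{ij}\Sigma_{il}\Sigma_{jl}\Big|\le C_0\kappa J\big(\|\chi\nabla^2A\|+\||\nabla A|\nabla\chi\|\big).\tag{5.5}$$

*Proof.* Let $\Omega=\nabla\chi\otimes\nabla\chi/\chi$, so that $\nabla^2\chi=\Sigma+\Omega$. Integrating $\operatorname{div}(|\nabla\chi|^2\nabla\chi/\chi)$ gives
$$\|\Omega\|^2=\int(\Delta\chi\operatorname{tr}\Omega+2\nabla^2\chi:\Omega)=\int(\operatorname{tr}\Sigma\operatorname{tr}\Omega+2\Sigma:\Omega)+3\|\Omega\|^2 .$$
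Thus $\|\Omega\|\le(1+\sqrt n/2)J$. Together with $\|\nabla\chi\|^2\le\|\Delta\chi\|$, this proves (5.1). The second inequality in (5.2) follows by Cauchy–Schwarz.

Let $s_h(x)=|\chi(x)-2\chi(x-h)+\chi(x-2h)|$, so that $\|s_h\|\le|h|^2\|\nabla^2\chi\|$. Because $\chi(x-2h)\ge0$,
$$\chi(x)\le\min\{\chi(x),2\chi(x-h)\}+s_h(x).$$
This proves the first inequality in (5.2). It also gives
$$\|\chi(V(\cdot-h)-V)\|\le3\|\chi(V-\Lambda)\|+|h|\,\|\nabla V\|_\infty\|s_h\|.$$
Since $\chi(V-\Lambda)=-\kappa\Delta\chi$, we obtain (5.3).

Differentiating $V=\Lambda-\kappa\Delta\chi/\chi$ gives $\chi^2\partial_iV=-\kappa\,\partial_l(\chi\Sigma_{il})$. Hence
$$\int\chi^2b_i\,\partial_iV=\kappa\int\chi\,\partial_lb_i\,\Sigma_{il},$$
which proves (5.4). For (5.5), apply the same identity to $b_i=\partial_jA_{ij}+2A_{ij}\partial_j\log\chi$, and note that $\int\chi^2A:\nabla^2V=-\int\chi^2b\cdot\nabla V$. ∎

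In the setting of §4, for any such $V$ put
$$E=\|\chi\rho\|,\qquad I=\|\chi\nabla g\|\le CE .$$
Lemma 7, (4.2) and $\int|h|^4K<\infty$ give, for small $\beta_0$,
$$\begin{gathered}\|\rho\nabla\chi\|^2\le C\beta JE,\qquad\int\chi^2\,K*|\nabla g|^2\le8I^2+C\beta^2J^2,\\ \int\chi^2\mathcal AV\le-a_0\kappa J^2+C\kappa E^2.\end{gathered}\tag{5.6}$$

Suppose that $V$ is Lipschitz in $t$ uniformly in $x$, and that $\kappa>0$ is Lipschitz in $t$. Then $\Lambda$ is locally Lipschitz, and for almost every $t$
$$\Lambda'=\int\chi^2V_t-\kappa'\|\nabla\chi\|^2.\tag{5.7}$$
Indeed, the variational expression with $\chi$ frozen at time $t$ lies below $\Lambda$ and equals it at time $t$.

## 6. Uniform bounds

Put $\theta=a_0/16$ and $\mathcal V=|g|^2+\theta\mathcal E$.

**Proposition 8 (soft maximum principle).** There are $c_1,C_1>0$ with the following property. Let $t\ge2$, $C_1\beta^2\le\kappa\le c_1$, and $V=\mathcal V-\sigma\langle x\rangle$. Then
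$$\int\chi^2V_t\le-c(\kappa J^2+E^2)+C\sigma .\tag{6.1}$$
In particular, $\Lambda_\kappa(\mathcal V(t))$ is nonincreasing for $t\ge2$.

*Proof.* Put $f^{ij}(x)=\int m^{ijl}_{q(x,t)}(h)\,\partial_lg(x-h)\,dh$. Each derivative falling on $q$ produces a factor $O(\rho)$. Therefore
$$|f|\le C\rho,\qquad|\partial_jf^{ij}|\le C_0\,\bar m*|\nabla g|+C\mathcal E,\qquad\mathcal Rg=\partial_{ij}f^{ij}+O(\mathcal E).$$
By (4.4), (4.5) and $|g|\le C\beta$,
$$V_t\le\mathcal AV-2a_0|\nabla g|^2+2g\cdot\partial_{ij}f^{ij}-\big(\tfrac{\theta\mu}2-C\beta\big)\mathcal E+2\theta K*|\nabla g|^2+C\sigma .$$

Two integrations by parts give
$$\int\chi^2g\cdot\partial_{ij}f^{ij}=-\int\chi^2\partial_ig\cdot\partial_jf^{ij}+\int\partial_i(\chi^2)\,\partial_jg\cdot f^{ij}+\int\partial_{ij}(\chi^2)\,g\cdot f^{ij}.$$
We bound the three terms in turn.

* By (3.3) and (5.2), the first is at most $C_0\delta I^2+C\beta I(J+E)$.
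* By (5.6), the second is at most $CI(\beta JE)^{1/2}$.
* By (5.1), the third is at most $C\beta JE$.

Their sum is at most $\frac{a_0}2I^2+C\beta JE+C\beta^2(J^2+E^2)$. Now use (5.6) for the remaining terms. Since $16\theta=a_0$, the multiples of $I^2$ cancel, and
$$\int\chi^2V_t\le-(a_0\kappa-C\beta^2)J^2-\big(\tfrac{\theta\mu}2-C\kappa-C\beta\big)E^2+C\beta JE+C\sigma .$$
Young's inequality gives (6.1) when $C_1$ is large and $c_1,\beta_0$ are small. For the last assertion, integrate (5.7) and let $\sigma\to0$. ∎

The next lemma recovers pointwise bounds from the soft maximum.

**Lemma 9.** Given $\iota>0$, there is $T_0\ge2$ such that, for small $\beta_0$ and all $t\ge T_0$,
$$\|g_0(t)\|_\infty\le\Lambda_{C_1\beta^2}(\mathcal V(t))^{1/2}+\iota\beta .$$

*Proof.* Test $\Lambda=\Lambda_{C_1\beta^2}(\mathcal V)$ with a rescaled bump function supported in $B_\varrho(x_0)$. This gives $\inf_{B_\varrho(x_0)}|g|^2\le\Lambda+C\beta^2\varrho^{-2}$. By (4.2),
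$$|g_0(x_0,t)|\le\Lambda^{1/2}+C\beta/\varrho+C\beta_0\beta+\varrho\|\nabla g_0(t)\|_\infty .$$

The band-limited function $g_0$ satisfies $\partial_tg_0=\lambda_0(-i\nabla)g_0+O(\beta_0\beta)$. For $\tau\ge1$, the multiplier $i\xi e^{\tau\lambda_0(\xi)}\eta(\xi/2)$ has a kernel of $L^1$ norm at most $C\tau^{-1/2}$. To see this, remove the translation factor $e^{-i\tau H'(0)\cdot\xi}$ and replace $\xi$ by $\xi/\sqrt\tau$. By (D), the result is $\tau^{-1/2}$ times a bounded family of Schwartz functions.

Duhamel's formula on $[t-T_0,t]$ therefore gives
$$\|\nabla g_0(t)\|_\infty\le C(T_0^{-1/2}+T_0\beta_0)\beta.$$
Choose $\varrho$ large, then $T_0$ large, then $\beta_0$ small. ∎

**Proposition 10.** If $\varepsilon$ is small and $\|\mathsf DW(0)\|_{C^\alpha}\le\varepsilon$, then $W$ is global and $\|\mathsf DW\|_{\alpha,[0,\infty)}\le C\varepsilon$. Two such solutions satisfy
$$\|W(t)-\tilde W(t)\|_\infty\le C\|W(0)-\tilde W(0)\|_\infty .$$

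*Proof.* We first show that, under the standing assumptions with $T\ge2T_0$,
$$\mathcal N[0,T]\le C\mathcal N[0,2T_0].\tag{6.2}$$
Take $\beta=\mathcal N[0,T]$ and $\iota=1/(8C_2)$. By (4.2) and the definition of $\mathcal E$,
$$\mathcal V(T_0)\le C\mathcal N[0,T_0]^2+C(\beta_0^2+e^{-\mu T_0})\beta^2,$$
with $C$ independent of $T_0$. Proposition 8, Lemma 9 and (4.1) give
$$\mathcal N[2T_0,T]\le C\mathcal N[0,T_0]+\big(\tfrac18+C\beta_0+Ce^{-\mu T_0/2}\big)\beta .$$
For large $T_0$ and small $\beta_0$, the bracket is at most $\frac12$. This proves (6.2).

*Global existence.* Take $r_0=0$ and $Z=0$. By (L1), the solution exists on $[0,2T_0]$, and the right side of (6.2) is at most $C'\varepsilon$. Suppose $\mathcal N[0,T]\le C'\varepsilon$. Then (L1) extends the solution to $T+1$ with $\mathcal N[0,T+1]\le C''\varepsilon\le\beta_0$. Estimate (6.2) restores the bound $C'\varepsilon$, and induction proves the first assertion.

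*Lipschitz dependence.* Let $Z$ solve the linearization about $W$, with $Z(0)\in C^{2+\alpha}$. By (L2) and (L3), its contribution to $\mathcal N[2,2+2T_0]$ is at most $C\|Z(0)\|_\infty$. Given $T\ge2+2T_0$, multiply $Z$ by a constant so that its contribution to $\mathcal N[2,T]$, if nonzero, equals $\beta_0/2$. Then (6.2), started at time $2$, gives
$$\beta_0/2\le C\varepsilon+C\|Z(0)\|_\infty .$$
For small $\varepsilon$ this implies $\sup_t\|Z(t)\|_\infty\le C\|Z(0)\|_\infty$. Apply this bound to $Z=\partial_sW^s$, where $W^s(0)=(1-s)W(0)+s\tilde W(0)$, and integrate over $s\in[0,1]$. ∎

## 7. Comparison with the Hamilton–Jacobi equation

**Proposition 11.** Let $W$ be a global solution with $\|\mathsf DW\|_{\alpha,[0,\infty)}\le\beta\le\beta_0$. Let $\Gamma$ be Lipschitz on $\mathbb R^n\times[0,\infty)$ with $|\nabla\Gamma|\le\beta$, and let $\nu\ge0$ be continuous on $[2,\infty)$. Suppose that
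$$\Gamma_t+H(\nabla\Gamma)\ge0\ \text{ a.e.},\qquad\nabla^2\Gamma(t)\le\nu(t)\,\mathrm{Id}\ \text{ in distributions for }t\ge2.$$
Then
$$\sup_x(\gamma-\Gamma)(t)\le\sup_x(\gamma-\Gamma)(0)+C\beta+C\int_2^{\max(t,2)}\nu .$$
If instead $\Gamma_t+H(\nabla\Gamma)\le0$ and $\nabla^2\Gamma\ge-\nu\,\mathrm{Id}$, the same bound holds with $\Gamma-\gamma$ in place of $\gamma-\Gamma$.

*Proof.* We prove the first statement. The proof of the second is identical after changing the signs of $\gamma,\psi,\Gamma$ and replacing $H(r)$ by $-H(-r)$.

Assume the initial supremum is finite. Since $(\gamma-\Gamma)_t\le C\beta$, it stays finite, and we need only consider $t\ge2$. We use §4 with $r_0=0$ and $Z=0$, so that $g=\nabla\psi$.

*Step 1: smoothing $\Gamma$.* Let $\bar\Gamma=e^\Delta\Gamma$ be the spatial Gaussian mollification. Then $\bar\Gamma-\Gamma$ and all spatial derivatives of $\bar\Gamma$ of positive order are $O(\beta)$. Put
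$$S=\nu\,\mathrm{Id}-\nabla^2\bar\Gamma\ge0.$$
Expand $H$ at $\nabla\bar\Gamma(x)$ and use the Gaussian Poincaré inequality $\mathbb E|f-\mathbb Ef|\le C\,\mathbb E|\nabla f|$ [18]. Since $\nabla^2\Gamma$ is a measure bounded above by $\nu\,\mathrm{Id}$, we get
$$e^\Delta H(\nabla\Gamma)-H(\nabla\bar\Gamma)\le C\beta\,e^\Delta|\nabla^2\Gamma|\le C\beta(\nu+\operatorname{tr}S).$$
Hence
$$\bar\Gamma_t+H(\nabla\bar\Gamma)\ge-C\beta(\nu+\operatorname{tr}S).\tag{7.1}$$

*Step 2: the potential.* Let
$$V=\psi-\bar\Gamma+\Theta\mathcal E-\sigma\langle x\rangle,\qquad\kappa=C_3\beta,\qquad0<\sigma\le\beta .$$
The constants $\Theta$ and $C_3\ge1$ will be chosen in this order, before $\beta_0$. We take $\beta_0$ so small that $\Theta^2\mathcal E\le1$ and $\kappa\le1$. Then $|\nabla V|\le C\beta$, and a bump function of unit width shows that
$$\sup V-C\kappa\le\Lambda_\kappa(V)\le\sup V.$$
By (5.7), it suffices to prove
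$$\int\chi^2V_t\le C(\nu+\sigma)\tag{7.2}$$
and then let $\sigma\to0$. Since $V_t\le C\beta$, we may assume $\nu(t)\le\beta$. In that case $|S|\le C\beta$.

By Taylor's formula and $|\nabla\psi-q|\le C\rho$,
$$H(\nabla\bar\Gamma)-H(\nabla\psi)\le-H'(q)\cdot\nabla(\psi-\bar\Gamma)+C(|\nabla V|^2+\mathcal E+\sigma).$$
Combining this with (4.3) and (7.1) gives
$$\begin{aligned}V_t\le{}&\mathcal AV+\mathcal RV+\mathcal R\bar\Gamma+C|\nabla V|^2-\tfrac{a_0}2\operatorname{tr}S+C(\nu+\sigma)\\&+C\mathcal E+\Theta(\mathcal E_t-\mathcal A\mathcal E-\mathcal R\mathcal E),\end{aligned}\tag{7.3}$$
with $C$ independent of $\Theta$. By (4.5), we can fix $\Theta$ so that the second line is at most $-\mathcal E+2\Theta K*|\nabla g|^2$.

*Step 3: integration against $\chi^2$.* Put
$$P=\int\chi^2\operatorname{tr}S,\qquad\mathcal Q=\kappa J^2+E^2+P+\nu+\sigma .$$
Constants in this step are independent of $C_3$. We use the identity
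$$\nabla^2\psi=\nabla^2V-\Theta\nabla^2\mathcal E+\nu\,\mathrm{Id}-S+O(\sigma).\tag{7.4}$$

(i) By (7.4), $\|\chi\nabla^2V\|^2\le C\mathcal Q$. So (5.4) with $b=\nabla V$ gives
$$\|\chi\nabla V\|^2\le C\sqrt\kappa\,\mathcal Q.$$

(ii) Multiply (7.4) by $\chi^2\nabla^2\psi$ and integrate. Apply (5.5) with $A=\nabla^2\psi$, which is $O(\rho)$ together with its derivatives. This gives
$$I^2\le C\beta\kappa J^2+C\kappa JE+C\beta(E^2+\nu+P+\sigma)\le C\sqrt\kappa\,\mathcal Q .$$
By (5.6), also $\int\chi^2K*|\nabla g|^2\le C\sqrt\kappa\,\mathcal Q$.

(iii) We have $\mathcal R\bar\Gamma(x)=-\int\partial_lm^{ijl}_{q(x,t)}(h)S_{ij}(x-h)\,dh$. Use (3.3), and (5.2) with $f=(\operatorname{tr}S)^{1/2}$. This gives
$$\int\chi^2|\mathcal R\bar\Gamma|\le C_0\delta P+C\beta J^2 .$$

(iv) Put $f^{ij}(x)=\int\partial_lm^{ijl}_{q(x,t)}(h)V(x-h)\,dh$. The kernel $\partial_lm_r^{ijl}$ and all its derivatives in $r$ and $h$ have integral zero. So (3.3) and (5.3) give
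$$\|\chi f\|\le(C_0\delta\kappa+C\beta)J.$$
For the same reason,
$$|\mathcal RV-\partial_{ij}f^{ij}|\le C\rho\int\langle h\rangle^{-d}|V(x-h)-V(x)|\,dh .$$
Move both derivatives onto $\chi^2$ and use (5.1) and (5.3). We obtain
$$\int\chi^2\mathcal RV\le C_0\delta\kappa J^2+C\beta J^2+C\kappa JE .$$

Insert (i)–(iv) and (5.6) into (7.3):
$$\int\chi^2V_t\le-\Big(\frac{a_0}2-\frac C{C_3}\Big)\kappa J^2-\frac{a_0}4P-E^2+C\sqrt\kappa\,\mathcal Q+C(\nu+\sigma).$$
Choose $C_3$ large and then $\beta_0$ small. This proves (7.2). ∎

## 8. Decay

**Proposition 12.** Let $W$ be as in Proposition 10, with $\varepsilon$ small. Suppose that $\gamma(y,0)-r_0\cdot y$ is within $M$ of a constant, where $M\ge\varepsilon$. Then $\gamma-\ell_{r_0}$ stays within $CM$ of that constant, and
$$\beta(\tau):=\|\mathsf D(W-W_{r_0})\|_{\alpha,[\tau,\infty)}\le\frac{C\bar M}{\sqrt{1+\tau}},\qquad\bar M=M+M^2.$$

*Proof.* We may take the constant to be zero. Necessarily $|r_0|\le C\varepsilon$, so $\beta(0)\le C\varepsilon\le CM$. Proposition 11 with $\Gamma=\ell_{r_0}$ and $\nu=0$ gives $|\gamma-\ell_{r_0}|\le CM$. Hence also $|\psi-\ell_{r_0}|\le CM$.

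Fix a large $\tau$ with $\beta(\tau)>0$. Apply §§4–6 with initial time $\tau$, with $\beta=\beta(\tau)$ and $Z=0$. Then $g=\nabla(\psi-\ell_{r_0})$. For $V=\mathcal V-\sigma\langle x\rangle$,
$$\|\chi g\|^2=-\int(\psi-\ell_{r_0})\operatorname{div}(\chi^2g)\le CM\big(I+\|\chi g\|\|\nabla\chi\|\big).$$
Using (5.1), $I\le CE$ and $E\le CM$, we get
$$\Lambda_\kappa(V)\le\|\chi g\|^2+\theta E^2\le C(ME+M^2J).$$

On $[\tau+2,2\tau]$, take $\kappa=\kappa_1:=\min\{c_1,\,C_1\beta^2+M^2\}$. The last bound gives $\Lambda_+^2\le C\bar M^2(\kappa_1J^2+E^2)$. So (6.1) yields
$$\Lambda'\le-c\Lambda_+^2/\bar M^2+C\sigma .$$
Integrating and letting $\sigma\to0$, we find $\Lambda_{\kappa_1}(\mathcal V(2\tau))\le C\bar M^2/\tau$.

On $[2\tau,3\tau]$, let $\sqrt\kappa$ decrease linearly from $\sqrt{\kappa_1}$ to $\sqrt{C_1}\beta$. By (5.7), (5.1) and (6.1),
$$\Lambda'\le-c\kappa J^2+C|\kappa'|J+C\sigma\le C\kappa'^2/\kappa+C\sigma\le CM^2/\tau^2+C\sigma .$$
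After time $3\tau$, keep $\kappa$ fixed. Thus $\Lambda_{C_1\beta^2}(\mathcal V(t))\le C\bar M^2/\tau$ for all $t\ge3\tau$.

Lemma 9, with $\iota=1/(8C_2)$, and (4.1) now give
$$\beta(4\tau)\le C\bar M\tau^{-1/2}+\tfrac14\beta(\tau)$$
for all $\tau$ above a fixed constant. Therefore $\sqrt{4\tau}\,\beta(4\tau)\le C\bar M+\frac12\sqrt\tau\,\beta(\tau)$. Iteration proves the claim. ∎

## 9. Proofs of the theorems

For a Lipschitz function $\Gamma$ with small spatial gradient, define $\Phi=\mathcal T\Gamma$ by
$$\Phi(y-\Gamma(y,t)e_1,t)=y_1 .$$
Every Lipschitz $\Phi$ with $\nabla\Phi$ uniformly near $e_1$ arises in this way, by inverting $x\mapsto(\Phi,x_2,\dots,x_n)$. At corresponding points,
$$\nabla\Phi=e_1+\frac{\nabla\Gamma}{1-\partial_1\Gamma},\qquad\Phi_t+\omega(\nabla\Phi)=\frac{\Gamma_t+H(\nabla\Gamma)}{1-\partial_1\Gamma},\tag{9.1}$$
where we used (2.3). In particular, $\mathcal T\ell_r=k\cdot x-\omega(k)t$.

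The value of $\mathcal T\tilde\Gamma-\mathcal T\Gamma$ at $y-\Gamma e_1$ equals $(\tilde\Gamma-\Gamma)(y)$ times a factor in $[\frac12,2]$. So $\mathcal T$ preserves sup distances up to a factor $2$. It also preserves touching from above or below by $C^1$ test functions. By (9.1), it identifies viscosity solutions of $\Gamma_t+H(\nabla\Gamma)=0$ with those of (1.2).

### Proof of Theorem 1

Put $\gamma(0)=\mathcal T^{-1}\phi_0$ and define $v(0)$ by (2.1). The chain rule gives $\|\mathsf DW(0)\|_{C^\alpha}\le C\varepsilon$.

Let $W$ be the solution from Proposition 10. Define $u$ by (2.1), and put $\phi=\mathcal T\gamma$. Then $u-p(\phi)$ is $v$ written in the $x$ coordinates, so $(u(t),\phi(t))$ is $C\|\mathsf DW(t)\|_{C^\alpha}$-admissible. The solution is unique among those that are $C^{2+\alpha,1+\alpha/2}$ on bounded time intervals, by linear uniqueness for the difference of two solutions. This proves (a).

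For (b), note that $u$ and $\tilde u$ are uniformly Lipschitz in space. Hence $\|W-\tilde W\|_\infty$ is comparable to $\|\phi-\tilde\phi\|_\infty+\|u-\tilde u\|_\infty$ at each time, and Proposition 10 applies. ∎

### Proof of Theorem 2

Let $\Gamma=\mathcal T^{-1}\Phi$, so that $\Gamma(0)=\gamma(0)$ and $|\nabla\Gamma|\le C\varepsilon$. For a constant $\nu>0$, take the inf-convolution
$$\Gamma_\nu(y,t)=\inf_h\big[\Gamma(y+h,t)+\tfrac\nu2|h|^2\big].$$
It is an infimum of viscosity solutions, hence a viscosity supersolution [4]. It has the Lipschitz bounds of $\Gamma$, so it is a supersolution almost everywhere. Moreover $\nabla^2\Gamma_\nu\le\nu\,\mathrm{Id}$ and $|\Gamma_\nu-\Gamma|\le C\varepsilon^2/\nu$.

Apply Proposition 11 to $\Gamma_\nu$ and to the corresponding sup-convolution. This gives
$$\|\gamma(t)-\Gamma(t)\|_\infty\le C(\varepsilon+\varepsilon^2/\nu+\nu t).$$
Take $\nu=\varepsilon(1+t)^{-1/2}$ and apply $\mathcal T$. ∎

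### Proof of Theorem 3

Suppose that $|\mathsf D(W-W_r)(t)|\le\varepsilon'$ on a ball of sufficiently large fixed radius about $y_0$. On that ball, $W(t)$ is $C\varepsilon'$-close in $C^2$ to some $W_r+c\mathbf e$, which represents a translate of the smooth wave train $p_k$. Hence
$$\operatorname{dist}_k\big(u(t);\,y_0-\gamma(y_0,t)e_1\big)\le C\varepsilon',\tag{9.2}$$
with $k$ given by (2.3). Part (a) follows from Proposition 12.

For (b), let $\Gamma=\mathcal T^{-1}\Phi$. Then $|\nabla^2\Gamma|=O(1/t)$, and the equation gives $|\partial_t\nabla\Gamma|=O(1/t)$. Proposition 11 yields $\|\gamma(t)-\Gamma(t)\|_\infty=O(\log t)$, which is the first claim.

Fix $(y_0,t)$ with $t$ large. Put $r_0=\nabla\Gamma(y_0,t)$, $\tau=\sqrt t$ and $\varrho=C_*\tau$, with $C_*$ a large constant. Let $\ell$ be the affine function of slope $r_0$ that agrees with $\gamma(\cdot,t-\tau)$ at $y_0$. On $B_{2\varrho}(y_0)$,
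$$\gamma(\cdot,t-\tau)-\ell=O(\log t+\tau^2/t)=O(\log t).$$

Let $\tilde W$ be the solution whose data at time $t-\tau$ are
$$\tilde v=v,\qquad\tilde\gamma=\ell+\eta_1\Big(\frac{y-y_0}{2\varrho}\Big)(\gamma-\ell).$$
Since $|\gamma-\ell|\le C\varepsilon|y-y_0|$, these data satisfy $\|\mathsf D\tilde W\|_{C^\alpha}\le C\varepsilon$. Proposition 12, with $M=O(\log t)$, gives
$$\|\mathsf D(\tilde W-W_{r_0})(t)\|_\infty=O(t^{-1/4}\log^2t).$$

At time $t-\tau$, the difference $W-\tilde W$ vanishes on $B_\varrho(y_0)$ and is $O(|y-y_0|)$ outside. By the weighted form of (L2) and by (L3), $\mathsf D(W-\tilde W)(t)=O(e^{C\tau-\varrho/2})$ on balls of fixed radius about $y_0$. For large $C_*$ this is $O(e^{-\tau})$. So (9.2) applies with $r=r_0$ and $\varepsilon'=O(t^{-1/4}\log^2t)$, uniformly in $y_0$.

Finally, the wave vector corresponding to $r_0$ is $\nabla\Phi(y_0-\Gamma(y_0,t)e_1,t)$. It differs from $\nabla\Phi(y_0-\gamma(y_0,t)e_1,t)$ by $O(t^{-1}\log t)$. Since $p_k$ is smooth in $k$, this completes the proof. ∎
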